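\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\bM}{\mathbf M}
\newcommand{\bn}{\mathbf n}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\newcommand{\fd}{\mathfrak d}
\DeclareMathOperator{\dist}{dist}

\title[Generic Type I singularities]{Generic Dynamics of Mean Curvature Flows with Type I Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study initial perturbations of mean curvature flows of closed embedded hypersurfaces in $\R^{n+1}$, for every $n\ge2$. In a monotone family of initial data, the parameters for which some weak flow has, at some time, a Type I singularity that is neither spherical nor cylindrical form a set of Hausdorff dimension zero. We assume nothing about the entropy, the uniqueness of tangent flows or the ends of the shrinkers. As a consequence, Huisken's genericity conjecture holds for Type I singularities in all dimensions. Asymptotically conical singularities are a special case. The proof approximates the rescaled flow by a polynomial of subexponential degree and applies a quantitative Sard lemma.
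\end{abstract}
\maketitle

\section{Introduction}

Sun and Xue \cite{SX} showed that an asymptotically conical singularity of a mean curvature flow can be avoided by a small change of the initial data. In this paper we show that all non-cylindrical Type I singularities can be avoided at once, in every dimension.

Hypersurfaces $\bM_\tau\subset\R^{n+1}$, $n\ge 2$, move by \emph{mean curvature flow} (MCF) if $\partial_\tau x=\vec H$. By a \emph{flow starting from} a closed embedded hypersurface $\bM_0$ we mean any integral Brakke flow with initial measure $\mathcal H^n\lfloor\bM_0$. We write $\bM_\tau$ for the time slices of its spacetime support. If $X=(x_0,\tau_0)$ is a point of the support with $\tau_0>0$, the \emph{rescaled mean curvature flow} (RMCF) centered at $X$ is
\[
M_t=e^{t/2}\big(\bM_{\tau_0-e^{-t}}-x_0\big).
\]
Its normal velocity is $\phi=\vec H+x^\perp/2$, and its stationary solutions are the \emph{shrinkers}. By the monotonicity formula \cite{H}, the tangent flows at $X$ are generated by possibly singular shrinkers, the subsequential limits of $M_t$ as $t\to\infty$.

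A \emph{cylinder} is a rotation of $\mathbb S^k(\sqrt{2k})\times\R^{n-k}$ with $0\le k\le n$, so spheres and hyperplanes are included. We call $X$ \emph{cylindrical} if all its tangent flows are cylinders of multiplicity one. Huisken's genericity conjecture predicts that for generic $\bM_0$ every point is cylindrical. We prove this for the following points.

\begin{definition}
The point $X$ is of \emph{Type I} if, in some $B_r(x_0)\times(\tau_0-r^2,\tau_0)$, the flow is smooth, properly embedded and of multiplicity one, with $|A|^2\le C/(\tau_0-\tau)$.

The point $X$ is \emph{tame} if there is $C$ with the following property. For every $K$ there is $t_K$ such that the RMCF centered at $X$ is smooth, properly embedded and of multiplicity one, with $|A|\le C$, in $\{|x|^2<Kt,\ t>t_K\}$.
\end{definition}

Type I points are tame, since for them the rescaled curvature is bounded on a ball of radius comparable to $e^{t/2}$. Neither definition restricts the flow away from $X$. In particular the flow may already have passed through arbitrary singularities.

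\begin{theorem}\label{thm:main}
Let $\{\bM^s_0\}_{s\in I}$, $I\subset\R$, be closed embedded hypersurfaces in $\R^{n+1}$ such that
\[
\dist(\bM_0^s,\bM_0^{s'})\ge c|s-s'|
\]
for some $c>0$. There is a set $\mathcal E\subset I$ of Hausdorff dimension zero such that, for $s\notin\mathcal E$, every tame point of every flow starting from $\bM^s_0$ is cylindrical.
\end{theorem}

The theorem applies to the graphs $\{x+sv_0(x)\bn(x):x\in\bM_0\}$, where $v_0$ is any smooth positive function and $|s|$ is small. The set $\mathcal E$ cannot be taken empty in general \cite{LZ}. We also obtain genericity in the sense of Baire.

\begin{theorem}\label{thm:residual}
For every $n\ge2$ there is a residual set of closed embedded hypersurfaces of $\R^{n+1}$, in the $C^\infty$ topology, such that every Type I point of every flow starting from one of them is cylindrical.
\end{theorem}

\begin{corollary}\label{cor:main}
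Let $\bM_0$ belong to this residual set, or let $\bM_0=\bM_0^s$ with $s\notin\mathcal E$.
\begin{enumerate}
\item If the smooth flow of $\bM_0$ satisfies $\max|A|^2\le C/(\tau_0-\tau)$ up to its first singular time $\tau_0$, then all its singularities at time $\tau_0$ are spherical or cylindrical.
\item No unit-regular flow starting from $\bM_0$ has, at any point, a multiplicity one tangent flow given by a nonflat asymptotically conical shrinker or by a closed shrinker other than the sphere.
\end{enumerate}
\end{corollary}

In \cite{SX} the flow has a single singular point at its first singular time, modeled on an asymptotically conical shrinker $\Sigma$. The conclusion there excludes the same $\Sigma$ from a neighborhood of that point. Corollary \ref{cor:main}(2) excludes all such shrinkers from all of spacetime. Theorem \ref{thm:main} allows any shrinkers of bounded curvature, including products $\Sigma'\times\R^d$ with $d$ arbitrary. On the other hand, \cite{SX} gives a quantitative drop of the Gaussian area for an open dense set of directions of perturbation, which we do not recover.

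\subsection{Generic MCFs}
The linearization of the RMCF at a shrinker is $\partial_th=L_\Sigma h$, where $L_\Sigma=\Delta-\frac12\langle x,\nabla\cdot\rangle+|A|^2+\frac12$. Let $\lambda_1(\Sigma)$ be the top of its spectrum in the Gaussian $L^2$ space. Colding and Minicozzi \cite{CM1} proved that $\lambda_1>1$ unless $\Sigma$ is a cylinder. In $\R^3$, Huisken's conjecture follows from the work of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS1,CCS,CCMS3} and the multiplicity one theorem of Bamler and Kleiner \cite{BK}. Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{DHS} have since shown that a generic flow in $\R^3$ has only finitely many singularities.

In higher dimensions, the closest result is that of Chodosh, Mantoulidis and Schulze \cite{CMS}, which builds on \cite{CCMS2}. They prove the conjecture for entropy at most $2$ in $\R^4$ and $\R^5$, and for entropy at most that of the circle in $\R^6$. They use monotone families and the fast separation of disjoint flows near an unstable shrinker, and we take both ideas from them.

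Their covering argument needs the hypothesis $2\lambda_1(\Sigma')>d$ for the non-cylindrical models $\Sigma'\times\R^d$. This is automatic for $d\le2$, so Corollary \ref{cor:main}(2) is within reach of their methods. It fails for any fixed $\Sigma'$ with $\lambda_1(\Sigma')<\infty$ once $d$ is large. Such products do occur as tangent flows of closed flows, by Chen, Lee, Sun and Zhao \cite{CLSZ}. What is new in Theorem \ref{thm:main} is that at tame points no relation between $\lambda_1$ and $d$ is needed, and that the exceptional set has dimension zero.

\subsection{A Sard theorem for the flow}
View $s$ as a function on the set of non-cylindrical singular points of the family. The separation estimate says, roughly, that this function varies by $r^{2\lambda_1}$ over distances $r$. Thus every such point is a critical point; compare \cite{CM2}. If $d>2\lambda_1$, the critical values could still fill an interval, as in Whitney's example \cite{Whi}. To rule this out we must use the smoothness of the dynamics. We follow the strategy of Yomdin \cite{Y1,Y2}, in three parts.

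First, the orbits that stay near shrinkers up to time $T$ fall into $e^{o(T)}$ classes of nearby orbits. This comes from the monotonicity formula, and it replaces the uniqueness of tangent flows. Second, on each class the time $T$ map is approximated by a polynomial of degree $e^{o(T)}$ in boundedly many variables. Third, this polynomial changes at the rate $e^{(1+\delta)T}$ when we pass to another flow of the family, but at most at the rate $e^T$ when we move the center of rescaling. A lemma in real algebraic geometry then bounds the set of parameters.

\subsection{What remains open}
We do not prove the full conjecture. Cutting off the RMCF at radius $R$ creates an error $e^{-cR^2}$, and we need it to be smaller than a large power of $e^{-T}$. This is the reason for the radius $\sqrt{Kt}$ in the definition of tameness. Tangent flows that are singular or have multiplicity are not covered. Neither are smooth tangent flows for which there is no curvature bound out to that radius. In particular our theorem does not contain that of \cite{CMS}.

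\subsection{Organization of the paper}
Section \ref{S:Sard} proves the lemma on polynomials. Section \ref{S:linear} treats the variational equation. In Section \ref{S:dyn} we count orbits and prove the main theorems. The graphical estimates used there are proved in Section \ref{S:graph}, and the estimate for slowly moving orbits in Section \ref{S:slow}. Appendix \ref{App} constructs the time-one maps.

\section{A Sard lemma for polynomials}\label{S:Sard}

This section contains the finite-dimensional statement to which Theorem \ref{thm:main} will be reduced. The variable $q$ will represent a flow and $Y$ a center of rescaling. For $m=1$ the lemma is a form of Yomdin's theorem on near-critical values \cite{Y1}. Hypothesis (2) lets us treat flows that depend on $s$ monotonically but perhaps not continuously.

We use effective quantifier elimination \cite[Chapters 11 and 14]{BPR} in the following form. Suppose a subset of $\R$ is defined by a first-order formula of a fixed shape, whose polynomials have degree at most $\fd\ge2$. Then it is a union of at most $\fd^C$ points and intervals, where $C$ depends only on the shape.

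\begin{lemma}\label{lem:Sard}
Let $P(q,Y)$ be a real polynomial on $\R^m\times\R^{m'}$ of degree at most $\fd$, where $\fd\ge2$. Let $\Theta>1$, $0<\kappa<1$ and $Z\subset\{|q|\le1\}\times[-1,1]^{m'}$. Suppose that at every $(q,Y)\in Z$:
\begin{enumerate}
\item $|P|\le1$ and $|\nabla_qP|\ge\Theta(1+|\nabla_YP|)$;
\item $|\nabla_qP\cdot(\tilde q-q)|\ge\kappa|\nabla_qP|\,|\tilde q-q|$ whenever $(\tilde q,\tilde Y)\in Z$ and $|\tilde q-q|\ge1/\Theta$.
\end{enumerate}
Let $N$ be a positive integer with $\Theta^{1/N}\ge2$. Then the projection of $Z$ to $\R^m$ is a union of at most $C\kappa^{-m}\Theta^{m/N}\fd^{CN}$ sets of diameter at most $C/(\kappa\Theta)$, where $C=C(m,m')$.
\end{lemma}

\begin{proof}
Put $\nu=\nabla_qP/|\nabla_qP|$ and $\sigma=\kappa\Theta^{-1/N}/C_1$, with $C_1$ large. Divide $Z$ into at most $C\sigma^{-m}$ parts, on each of which $|\nu-e|\le\sigma$ for a fixed unit vector $e$. In such a part, (2) gives
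\begin{equation}\label{eq:chord}
|\tilde q-q|\le\max\{1/\Theta,\ 2\kappa^{-1}|e\cdot(\tilde q-q)|\}.
\end{equation}

Consider a subset of this part whose projection has diameter at most $r$, and so lies in a closed ball $B$ of radius $r$. Let $W$ be the compact set of points of $B\times[-1,1]^{m'}$ where (1) and $|\nu-e|\le\sigma$ hold. For each value $v$ of $e\cdot q$ on $W$, let $z(v)=(q(v),Y(v))$ be the lexicographically smallest point of $W$ with $e\cdot q=v$.

The map $z$ is semialgebraic. Away from finitely many $v$ it is locally $C^1$, and its coordinates and $P\circ z$ are locally monotone. The domain of $z$ and these exceptional values are defined by formulas of a fixed shape. So the domain is a union of at most $\fd^C$ points and open intervals $J$, on each of which $z$ is $C^1$ and these functions are monotone. On $J$, the chain rule and (1) give
\[
1=e\cdot q'\le|\nu\cdot q'|+\sigma|q'|\le\Theta^{-1}\big(|(P\circ z)'|+|Y'|\big)+\sigma|q'|.
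\]
Integrating and using monotonicity, we get $|J|\le C(\Theta^{-1}+\sigma r)$. By \eqref{eq:chord} and the choice of $C_1$, our subset splits into at most $\fd^C$ sets whose projections have diameter at most $\Theta^{-1/N}r+C/(\kappa\Theta)$. Start with $r=2$ and repeat this $N$ times.
\end{proof}

\section{The asymptotic behavior of solutions to the variational equation}\label{S:linear}

In this section we fix notation for graphs over an RMCF and prove two facts about the linearized equation. Positive solutions grow faster than $e^t$ near a non-cylindrical point. The fundamental solution is close to an operator of bounded rank.

\subsection{Regular flows}
An RMCF is \emph{$\Lambda$-regular} in an open subset of spacetime if there it is smooth, properly embedded and of multiplicity one, $|A|\le\Lambda$, and the normal segments of length $1/\Lambda$ at distinct points of a time slice are disjoint. All derivatives of $A$ are then bounded in the interior \cite{EH}. The next lemma, proved in Section \ref{S:graph}, shows that the last condition is automatic in our setting.

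\begin{lemma}\label{lem:reach}
Let $\rho(t)=\sqrt{Kt}$ or $\rho(t)=t$. Suppose an RMCF is smooth, properly embedded and of multiplicity one, with $|A|\le C_*$, on $\{|x|<4\rho(t)\}$ for all large $t$. Then it is $\Lambda$-regular on $\{|x|<\rho(t)\}$ for all large $t$, where $\Lambda=\Lambda(n,C_*)$.
\end{lemma}

Constants may depend on $n$ and $\Lambda$ from now on. We put $\rho_0=\sqrt{2n}+1$. By comparison with a shrinking sphere, an RMCF centered at a point of the support always meets $\overline{B_{\rho_0-1}}$.

We parametrize an RMCF by the \emph{trajectories} $\partial_tx=\vec H+x/2$. On a regular flow the metric then changes at a bounded rate. So the parabolic Schauder and Harnack estimates \cite{Li} hold with uniform constants, however far we are from the origin. A trajectory starting at $y$ is at $e^{\sigma/2}y+O(1)$ after a time $\sigma\le1$. Also $(\partial_t-\Delta)|x|^2=|x|^2-2n$.

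If another RMCF is the normal graph over $M_t$ of a function $f$ that is small in $C^1$, then
\begin{equation}\label{eq:graph}
\partial_tf=\cJ f+Q(f),\qquad \cJ=\Delta+|A|^2+\tfrac12,\qquad Q(f)=Q^{ij}\nabla_i\nabla_jf+Q_0.
\end{equation}
Here $Q^{ij}$ and $Q_0$ are rational functions of $(f,\nabla f)$ with coefficients built from $A$ and $\nabla A$. They vanish at $0$ to first and second order, respectively. Indeed, let $\mathbf N$ be the normal of the graph with $\langle\mathbf N,\bn\rangle=1$, and let $\vec H_f$ be its mean curvature vector. Then $\partial_tf=\frac f2+\langle\vec H_f-\vec H-f\partial_t\bn,\mathbf N\rangle$.

The \emph{variational equation} is $\partial_th=\cJ h$. On a static shrinker, in the normal parametrization, it reads $\partial_th=L_\Sigma h$. An \emph{$\eps$-perturbed equation} is one of the form
\[
\partial_th=\cJ h+a\cdot\nabla^2h+b\cdot\nabla h+ch,\qquad |a|,|b|,|c|\le\eps .
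\]
Regular flows that are close in Hausdorff distance are graphs over each other, and by interpolation the graph function is small in every $C^k$. The difference of two such graph functions solves a perturbed equation with smooth, uniformly controlled coefficients. So the Schauder estimates apply to it.

\begin{lemma}\label{lem:gauss}
There are $C,\gamma,\eps_0>0$ with the following property. Let $h$ solve an $\eps_0$-perturbed equation, for $j\le t\le j+\sigma\le j+1$, on the trajectories of a $\Lambda$-regular flow that start in an open set $\Omega\Subset M_j$. Label the trajectories by their initial points. Then for $y_0\in\Omega$,
\[
|h(y_0,j+\sigma)|\le C\sup e^{-\gamma|y-y_0|^2}|h(y,t)|,
\]
where the supremum is over the parabolic boundary of $\Omega\times[j,j+\sigma]$.
\end{lemma}

\begin{proof}
The gradient and Hessian of $|y-y_0|^2$ on $M_t$ are bounded by $C(1+|y-y_0|)$. Hence $\exp\big(C'(t-j)+\gamma(1+t-j)|y-y_0|^2\big)$ is a supersolution when $\gamma$ is small and $C'$ is large. Apply the maximum principle.
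\end{proof}

We will use the weights $w=(1+|x|^2)^p$. Note that $w(e^{-1/2}x)/w(x)\to e^{-p}$ as $|x|\to\infty$. So, given $C,\gamma,K>0$, there are $p$ and $R_0$ such that
\begin{equation}\label{eq:weight}
C\sup_y e^{-\gamma|y-e^{-1/2}x|^2}w(y)\le\tfrac12e^{-K}w(x)\qquad\text{for }|x|\ge R_0 .
\end{equation}
We always take $R_0\ge\rho_0+4n\Lambda$.

\subsection{The growth of positive solutions}

\begin{proposition}\label{prop:growth}
Let $M_t$ be the RMCF centered at a tame point that is not cylindrical. There is $\delta\in(0,1)$ such that for every $R_1>\rho_0$ there are $R_2,t_*,\eps_*,C>0$ with the following properties.
\begin{enumerate}
\item For $t\ge t_*$, the set $M_t\cap B_{R_1}$ lies in one component of $M_t\cap B_{R_2}$.
\item Let $t_*\le a<b$ be integers, and let $h\ge0$ solve an $\eps_*$-perturbed equation in $B_{R_2}\times[a,b]$. Then
\[
\inf_{B_{R_1}}h(\cdot,b)\ge C^{-1}e^{(1+\delta)(b-a)}\inf_{B_{\rho_0}}h(\cdot,a).
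\]
\item For such $h$ and integers $a<j<b$, we have $\sup_{B_{R_1}}h(\cdot,j)\le C\inf_{B_{R_1}}h(\cdot,j+1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of subsequential limits of $M_t$. By Lemma \ref{lem:reach} and the monotonicity formula, $\mathcal T$ is a compact connected set of $\Lambda$-regular shrinkers in $C^\infty_{\rm loc}$. Along any sequence of times tending to infinity, the flow subconverges smoothly to a static flow in $\mathcal T$. Each $\Sigma\in\mathcal T$ is connected, since any two shrinkers intersect \cite{CCMS1}.

If one tangent flow is a multiplicity one cylinder, then all are. This is \cite[Theorem 0.2]{CIM}; for a hyperplane it holds because the density is one. So $\mathcal T$ contains no cylinder. By \cite[Theorems 0.17 and 9.36]{CM1}, a complete embedded shrinker of polynomial volume growth that is not a cylinder has $\lambda_1>1$. Now $\lambda_1$ is a supremum of Rayleigh quotients of compactly supported functions, so it is lower semicontinuous. Hence $\lambda_1>1+\delta$ on $\mathcal T$ for some $\delta\in(0,1)$.

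By compactness, points of $M_t\cap B_{R_1}$ can be joined in $M_t$ by paths of bounded length when $t$ is large. This gives (1), and (3) follows from the Harnack inequality.

For (2), fix $\zeta\in C_c^\infty(B_{\rho_0})$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{\rho_0-1}$. Given $\Sigma\in\mathcal T$, choose a connected compact smooth domain in $\Sigma$ that contains $\Sigma\cap B_{R_1+2}$ and whose top Dirichlet eigenvalue exceeds $1+\delta$. Let $v$ solve $\partial_tv=L_\Sigma v$ on it, with zero boundary values and $v(\cdot,0)=\zeta$. Use the strong maximum principle and compare with the first eigenfunction. We find that on $\overline{B_{R_1+1}}$ we have $v(\cdot,1)>0$, and $v(\cdot,k)>2e^{(1+\delta)k}$ for some integer $k=k(\Sigma)$.

Suppose that $j$ is large, $M_j$ is close to $\Sigma$, and $\eps_*$ is small. Then $v$, transplanted to the flow during $[j,j+k]$, solves the perturbed equation up to an arbitrarily small error. The maximum principle gives
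\[
\inf_{B_{R_1}}h(\cdot,j+k)\ge e^{(1+\delta)k}\inf_{B_{\rho_0}}h(\cdot,j),\qquad
\inf_{B_{R_1}}h(\cdot,j+1)\ge c(\Sigma)\inf_{B_{\rho_0}}h(\cdot,j).
\]
Cover $\mathcal T$ by finitely many such neighborhoods. Iterate the first inequality, and use the second for the boundedly many remaining steps.
\end{proof}

\subsection{The time-one maps}
From now on $R$ is a large radius. All flows are assumed $\Lambda$-regular in $B_{100R}$ during the time interval under discussion, enlarged by one unit at each end. We write $\omega=e^{-\gamma_0R^2}$, where $\gamma_0=\gamma_0(n,\Lambda)>0$ is small enough for Propositions \ref{prop:Phi} and \ref{prop:dist} below.

Fix a flow $M_t$ and a cutoff function $0\le\chi\le1$, with bounded derivatives, that equals $1$ on $B_R$ and is supported in $B_{6R/5}$. For an integer $j$, let $E_j$ be the Banach space of complex $C^{2,\alpha}$ functions on $M_j$ that vanish outside $B_{6R/5}$. Choose a smooth domain $\Omega_j$ with $M_j\cap B_{2R}\subset\Omega_j\subset M_j\cap B_{3R}$. The following is proved in Appendix \ref{App}.

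\begin{proposition}\label{prop:Phi}
There is $\Gamma=\Gamma(n,\Lambda)$ and there are holomorphic maps
\[
\Phi_j:\{g\in E_j:\|g\|<e^{-\Gamma}\}\to E_{j+1}
\]
with the following properties.
\begin{enumerate}
\item $\Phi_j$ preserves real functions, $\Phi_j(0)=0$, and $\Phi_j$ is $e^\Gamma$-Lipschitz.
\item If another flow is the graph of a sufficiently small function $f$ over $M_t\cap B_{10R}$ for $t\in[j-1,j+1]$, then $\|\chi f(j+1)-\Phi_j(\chi f(j))\|\le\omega$.
\item For real $g$, we have $D\Phi_j(g)h=\chi v(\cdot,j+1)$. Here $v$ solves a $C\|g\|$-perturbed equation on the trajectories starting in $\Omega_j$, with initial value $h$ and zero boundary values.
\end{enumerate}
\end{proposition}

By (1), a composition of $k$ consecutive maps is holomorphic and bounded by $1$ on the ball of radius $e^{-\Gamma k}$. We will apply the Cauchy estimates on this ball. The next proof is the volume contraction argument of Constantin, Foias and Temam \cite{CFT}.

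\begin{proposition}\label{prop:rank}
For every $K$ there are $m(K)$ and $C$, independent of $R$ and of the flow, with the following property. For all $a<b$, the operator $D\Phi_{b-1}(0)\cdots D\Phi_a(0)$ is within distance $CR^Ce^{-K(b-a)}$ of a real operator of rank at most $m(K)$.
\end{proposition}

\begin{proof}
Let $v$ solve the variational equation with zero boundary values. The area element evolves by the factor $\frac n2-H^2$, and $\partial_t|x|^2\ge|x|^2-C|x|$. Integrating by parts, we obtain
\[
\frac d{dt}\int\frac{v^2}w\le\int\Big(-|\nabla v|^2+\big(C-\tfrac p2+C_p\mathbf 1_{B_{R_p}}\big)v^2\Big)\frac1w,
\]
where $C$ does not depend on $p$. Cover $M_t\cap B_{R_p}$ by $m_p$ small geodesic balls with bounded overlap. If $v$ has mean zero on each of them, the Poincar\'e inequality bounds the right side by $(C-\frac p2)\int v^2/w$. For every $v$, the right side is at most $(C+C_p)\int v^2/w$.

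Take $k$ independent solutions. The logarithmic derivative of their Gram determinant in $L^2(1/w)$ is the trace, on their span, of the quadratic form on the left side. It is therefore at most
\[
m_p(C+C_p)+(k-m_p)(C-\tfrac p2).
\]
This is at most $-2Kk$ if we choose first $p$ and then $k$ large. Multiplication by $\chi$ does not increase Gram determinants. So on $L^2(1/w)$, the product of the $k$ largest singular values of a composition of $i$ of our operators is at most $e^{-Kki}$. In particular the $k$-th singular value is at most $e^{-Ki}$.

Apply this to all the factors except the last. The inclusion $E_a\subset L^2(1/w)$ has norm at most $CR^C$. By the interior estimates, so has $D\Phi_{b-1}(0):L^2(1/w)\to E_b$.
\end{proof}

\section{The dynamics in a neighborhood of the shrinkers}\label{S:dyn}

In Section \ref{SS:dist} we state two estimates for the distance between RMCFs. In Section \ref{SS:count} we use them to count orbits. Theorem \ref{thm:main} is proved in Section \ref{SS:proof}, and its consequences in Section \ref{SS:generic}.

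\subsection{The distance between two RMCFs}\label{SS:dist}
For two flows $M_t,M'_t$ and $x\in M_t\cup M_t'$, put
\[
D(x,t)=\min\{1,\ \dist(x,M_t)+\dist(x,M'_t)\},\qquad
d_t=\max\Big\{\omega^{1/2},\ \sup_{|x|\le R}\frac{D(x,t)}{w(x)}\Big\}.
\]
The \emph{diameter} of a set of flows at time $t$ is the supremum of $d_t$ over its pairs.

\begin{proposition}\label{prop:dist}
There are $C,\gamma>0$ such that for $\sigma\in[0,1]$ and $|x|\le20R$,
\[
D(x,t+\sigma)\le C\sup_{|y-e^{-\sigma/2}x|\le R/3}e^{-\gamma|y-e^{-\sigma/2}x|^2}D(y,t)+\omega .
\]
\end{proposition}

This is proved in Section \ref{S:graph}. Given $K$, choose $p$ and $R_0$ by \eqref{eq:weight}. For large $R$ we get, with $C$ depending on $p$,
\begin{gather}
d_{j+1}\le Cd_j,\qquad D(x,j+\sigma)\le Cw(x)d_j\quad\text{for }|x|\le R/2,\label{eq:D1}\\
D(x,j+1)\le e^{-K}w(x)d_j\quad\text{for }R_0\le|x|\le R,\label{eq:D2}\\
D\le CR^{2p}d_j\quad\text{on }B_{12R}\times[j+10,j+40].\label{eq:D3}
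\end{gather}
For \eqref{eq:D3}, note that a bound on $B_\rho$ gives a bound on $B_{e^{1/2}(\rho-R/3)}$ one unit of time later. Starting from $\rho=R$, nine steps reach $14R$.

Unless we say otherwise, $p$ and $R_0$ are those for $K=2$, chosen so that \eqref{eq:weight} also applies to the kernel of Lemma \ref{lem:gauss}. We enlarge $\Gamma$ to an integer $\Gamma\ge10$ such that $d_{j+1}\le e^\Gamma d_j$.

Write $\|\phi\|^2=\int_{M_t}|\phi|^2e^{-|x|^2/4}$. The next proposition, proved in Section \ref{S:slow}, says that slowly moving orbits separate slowly.

\begin{proposition}\label{prop:slow}
For every $\mu>0$ there are $\kappa,C>0$ with the following property. Let $R\ge C$, and let $a$ and $\ell'\ge1$ be integers. Suppose two flows have entropy at most $\Lambda$ and meet $B_{\rho_0}$ during $[a,a+\ell']$. Suppose that $d_a\le\kappa$, and that both satisfy
\begin{equation}\label{eq:slow}
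\ell'\int_a^{a+\ell'}\|\phi\|^2\,dt\le\kappa .
\end{equation}
Then for all integers $j\in[a,a+\ell']$,
\[
d_j\le C\big(e^{\mu(j-a)}d_a+e^{-\mu(a+\ell'-j)/2}\big).
\]
\end{proposition}

\subsection{Counting the orbits}\label{SS:count}
Let $\beta$ be the reciprocal of an integer larger than $20\Gamma+3$, and put $N=20\Gamma/\beta$. Let $\ell$ be a large multiple of $N/\beta$. We set
\begin{gather*}
T=\ell^3,\qquad u=\beta T,\qquad R^2=100\,\Gamma T/\gamma_0,\\
t_1=(20\Gamma+1)u,\qquad t_2=t_1+u,\qquad t_3=t_2+u.
\end{gather*}
Thus $\omega=e^{-100\Gamma T}$. We write $a\lesssim b$ if $a\le CT^Cb$, with $C$ independent of $\ell$.

Call a flow \emph{admissible} if, for $t>u-2$, it is $\Lambda$-regular in $B_{100R}$, meets $B_{\rho_0}$ and has entropy at most $\Lambda$. By the monotonicity formula, such a flow satisfies $\int_u^\infty\|\phi\|^2dt\le C$.

\begin{proposition}\label{prop:count}
There is $C_0=C_0(n,\Lambda)$ such that, for every $\mu>0$ and all large $\ell$, any set of admissible flows can be divided into at most $e^{C_0(u+\mu T)}$ classes with the following property. Any two flows in a class satisfy, for integers $j$,
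\[
d_j\le e^{-17\Gamma u}\quad(t_1\le j\le t_3+50),\qquad d_j\le e^{-9\Gamma\ell}\quad(t_1\le j\le T).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: from $u$ to $t_1$.} Fix a small $\eps_1=\eps_1(n,\Lambda)$. By compactness for the Hausdorff distance, boundedly many classes suffice to make the diameter at time $u$ at most $\eps_1$.

Suppose a class has diameter at most $r$ at time $j$, where $e\,\omega^{1/2}\le r\le\eps_1$. By \eqref{eq:D1} and the Schauder estimates, at time $j+1$ its members are graphs over one of them in $B_{R_0+1}$, with $C^1$ norms at most $Cr$. By the Arzel\`a--Ascoli theorem, the class splits into $N_0(n,\Lambda)$ classes in which these functions differ by at most $r/e$. By \eqref{eq:D2}, the new classes have diameter at most $r/e$ at time $j+1$.

After $20\Gamma u$ steps we have at most $e^{Cu}$ classes, of diameter at most $e^{-20\Gamma u}$ at time $t_1$. The first assertion follows from $d_{j+1}\le e^\Gamma d_j$.

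\textbf{Step 2: slow and fast blocks.} Put $\eta=e^{-10\Gamma\ell}$ and $\ell'=\lceil1+20\Gamma/\mu\rceil\ell$. Divide $[t_1,T]$ into at most $\ell^2$ blocks $[a,a+\ell]$. Call a block \emph{slow} for a flow if \eqref{eq:slow} holds, and \emph{fast} otherwise. The intervals $[a,a+\ell']$ have bounded overlap and $\int\|\phi\|^2\le C$, so each flow has at most $C(\mu)\ell$ fast blocks. At the cost of a factor $2^{\ell^2}$, we may assume that all flows in a class have the same fast blocks.

Put $\theta_a=\mu$ for a slow block and $\theta_a=\Gamma$ for a fast one. If a class has diameter at most $\eta$ at time $a$, then by Proposition \ref{prop:slow} its diameter is at most $Ce^{\theta_a\ell}\eta$ at the integer times of the block.

\textbf{Step 3: splitting at the end of a block.} Choose a member of such a class as the reference flow. By \eqref{eq:D3}, the other members are graphs of functions $f$ over it from time $a+10$ to $a+\ell$, and
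\[
\|\chi f(a+11)\|\lesssim\eta,\qquad\|\chi f(a+\ell-1)\|\lesssim e^{\theta_a\ell}\eta .
\]
Let $\Psi=\Phi_{a+\ell-2}\circ\dots\circ\Phi_{a+11}$. By Proposition \ref{prop:Phi} and the Cauchy estimates,
\[
\|\chi f(a+\ell-1)-D\Psi(0)\chi f(a+11)\|\lesssim e^{2\Gamma\ell}\eta^2+e^{\Gamma\ell}\omega .
\]
By Proposition \ref{prop:rank} with $K=2$, all the functions $\chi f(a+\ell-1)$ therefore lie within $e^{-\ell}\eta$ of one subspace of dimension at most $m(2)$. So the class splits into $\lesssim e^{m(2)\theta_a\ell}$ classes in which these functions differ by at most $\eta/R$. By Proposition \ref{prop:dist}, the new classes have diameter at most $\eta$ at time $a+\ell$.

We do this for each block in turn. Steps 2 and 3 multiply the number of classes by at most
\[
2^{\ell^2}(CT^C)^{\ell^2}\exp\big(m(2)(\mu T+C(\mu)\Gamma\ell^2)\big)=e^{m(2)\mu T+o(T)} .
\]
The second assertion follows from $d_{j+1}\le e^\Gamma d_j$ inside each block.
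\end{proof}

\subsection{Proof of the main theorem}\label{SS:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal E$ be the set of $s$ for which some flow starting from $\bM_0^s$ has a tame point that is not cylindrical. For each $s\in\mathcal E$ choose one such flow $\bM^s_\tau$ and one such point $X_s$, and let $M^s_t$ be the RMCF centered at $X_s$. The support of a Brakke flow lies in the level set flow \cite[Section 10]{I}, and the distance between level set flows does not decrease \cite{ES}. So
\begin{equation}\label{eq:avoid}
\dist(\bM^s_\tau,\bM^{s'}_\tau)\ge c|s-s'|\qquad\text{for all }\tau .
\end{equation}

\textbf{Step 1: reduction to one class.} By Lemma \ref{lem:reach}, $\mathcal E$ is a countable union of sets on each of which the following hold with fixed $\Lambda$ and $\delta$:
\begin{itemize}
\item $|X_s|$ and the entropy of $\bM_0^s$ are at most $\Lambda$;
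\item for every $K_0$, the flow $M^s_t$ is $\frac\Lambda2$-regular on $\{|x|^2<K_0t\}$ for large $t$;
\item Proposition \ref{prop:growth} holds with the exponent $\delta$.
\end{itemize}
Fix one of these sets and $\eps>0$. It suffices to show that its dimension is at most $9\eps/\delta$.

Put $\varrho=e^{-t_3-11\Gamma u}$. Choose $\beta$ and $\mu$ so small that, for large $\ell$,
\begin{equation}\label{eq:choice}
t_3\le\delta T/8,\qquad \varrho^{-(n+2)}e^{C_0(u+\mu T)}\le e^{\eps T}.
\end{equation}
Let $p',R_0'$ be given by \eqref{eq:weight} for $K=1/\beta$, and let $R_1=\max\{R_0,R_0'\}+2$. Choose $K_0$ so that $B_{200R}\times(u-2,\infty)\subset\{|x|^2<K_0t\}$ for large $\ell$.

After a further countable decomposition, we may work with a set $S$ on which the starting time of regularity for this $K_0$, and the constants of Proposition \ref{prop:growth} for this $R_1$, are uniform. We will show that for all large $\ell$,
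\begin{equation}\label{eq:goal}
S\text{ is covered by }e^{3\eps T}\text{ sets of diameter at most }Ce^{-\delta T/3}.
\end{equation}
This gives $\dim S\le9\eps/\delta$ and proves the theorem.

The flows $M^s$, $s\in S$, are admissible. Divide $S$ according to Proposition \ref{prop:count}, and then according to the cube of side $\varrho$ that contains $X_s$. By \eqref{eq:choice} there are at most $Ce^{\eps T}$ classes. Fix one of them, $\mathcal C$, and take one of its members as the reference flow $M_t$.

Let $X_0$ be the center of the cube, and write $X_s=X_0+\varrho Y_s$ with $Y_s\in[-\frac12,\frac12]^{n+2}$. For $Y\in[-1,1]^{n+2}$, let $M^{s,Y}_t$ be the rescaling of $\bM^s$ centered at $X_0+\varrho Y$. Moving the center by a small vector $Z$ moves the rescaled flow in $B_{100R}$ by at most $Ce^t|Z|$, as long as this number is small.

By Proposition \ref{prop:count} and \eqref{eq:D3}, all the flows $M^{s,Y}$, $s\in\mathcal C$, are therefore graphs of functions $f^{s,Y}$ over $M_t\cap B_{10R}$ for $t_2-1\le t\le t_3+40$. Their $C^{2,\alpha}$ norms are at most $e^{-10\Gamma u}$. For $Y=Y_s$ the graph persists up to time $T+1$, with norm at most $e^{-8\Gamma\ell}$. We put $F_s(Y)=\chi f^{s,Y}(t_3)\in E_{t_3}$.

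\textbf{Step 2: reduction to finite dimensions.} We claim that all the $F_s(Y)$ lie within $5e^{-20\Gamma T}$ of a real subspace $V$ whose dimension is bounded independently of $\ell$.

Divide $[t_2,t_3]$ into $N$ equal intervals. Let $\Psi_0,\dots,\Psi_{N-1}$ be the compositions of the maps $\Phi_j$ over them, and put $r=e^{-10\Gamma u}$. Proposition \ref{prop:rank} with $K=2N$ gives operators $\mathcal A_i$ of bounded rank with $\|D\Psi_i(0)-\mathcal A_i\|\lesssim e^{-2u}$. By the Cauchy estimates, on the ball of radius $2r$ the map $\Psi_i-\mathcal A_i$ is $e^{-u}$-Lipschitz. On the same ball, $\Psi_i$ is within $e^{-Nu}$ of its Taylor polynomial of degree $N$.

Let $V_0=0$. Let $V_{i+1}$ be spanned by the real range of $\mathcal A_i$ and the values of this Taylor polynomial on $V_i$. These spaces have bounded dimension. Put $g_i=\chi f^{s,Y}(t_2+iu/N)$, and let $v\in V_i$ be nearest to $g_i$, so that $\|v\|\le2r$. We have $\|g_{i+1}-\Psi_i(g_i)\|\le Te^{\Gamma T}\omega\le e^{-Nu}$ and
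\[
\Psi_i(g_i)=\Psi_i(v)+\mathcal A_i(g_i-v)+\big[(\Psi_i-\mathcal A_i)(g_i)-(\Psi_i-\mathcal A_i)(v)\big].
\]
Hence $\dist(g_{i+1},V_{i+1})\le e^{-u}\dist(g_i,V_i)+2e^{-Nu}$. Since $Nu=20\Gamma T$, the claim holds with $V=V_N$.

Changing $Y$ translates a smooth MCF of bounded geometry in spacetime. By the implicit function theorem, the derivatives of $F_s$ of order $N+1$ are bounded by $C(\varrho e^{t_3})^{N+1}\le Ce^{-20\Gamma T}$. Let $\mathcal V$ be the space of $V$-valued polynomials in $Y$ of degree at most $N$ in each variable. Interpolate $F_s$ on a fixed grid, and replace the values at the nodes by nearest points of $V$. We obtain $q_s\in\mathcal V$ with
\begin{equation}\label{eq:qs}
\sup_{Y\in[-1,1]^{n+2}}\|q_s(Y)-F_s(Y)\|\le Ce^{-20\Gamma T}.
\end{equation}
The dimension of $\mathcal V$ is at most some $m$ independent of $\ell$. Give $\mathcal V$ a Euclidean norm $|\cdot|$ equivalent to $\sup_Y\|q(Y)\|$, with constants depending only on $m$. Then $|q_s|\le1$.

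\textbf{Step 3: the polynomial.} Fix $x_*\in M_T\cap B_{\rho_0}$ and put
\[
G(g)=(\Phi_{T-1}\circ\dots\circ\Phi_{t_3})(g)(x_*).
\]
Let $\mathcal B_s\subset E_{t_3}$ be the ball of radius $e^{-2\Gamma T}$ about $F_s(Y_s)$. By Proposition \ref{prop:Phi}, the orbit of any $g\in\mathcal B_s$ stays within $2e^{-\Gamma T}$ of $\chi f^{s,Y_s}(j)$. So it has norm at most $e^{-7\Gamma\ell}$, and $G$ is holomorphic on $\mathcal B_s$.

Group the maps $\Phi_j$ into blocks of $\ell$ maps, and replace each block by its Taylor polynomial of degree $T$ at $0$. On the ball of radius $e^{-6\Gamma\ell}$ this creates an error of at most $e^{-\ell T}$. Later blocks amplify the error by at most $e^{\Gamma T}$. We obtain one polynomial $\Pi$ on $E_{t_3}$, of degree at most $T^{\ell^2}=e^{o(T)}$, such that $|\Pi-G|\le e^{-\ell T/2}$ on every $\mathcal B_s$. By the Cauchy estimates,
\begin{equation}\label{eq:DPi}
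\|D\Pi-DG\|\le e^{-\ell T/4}\qquad\text{at }q_s(Y_s).
\end{equation}
Define $P(q,Y)=\Pi(q(Y))$. This is a real polynomial on $\mathcal V\times\R^{n+2}$ of degree $e^{o(T)}$.

\textbf{Step 4: moving the center.} We claim that
\begin{equation}\label{eq:dY}
|P|\le1\quad\text{and}\quad|\nabla_YP|\le Ce^T\qquad\text{at }(q_s,Y_s).
\end{equation}
For complex $Y$ with $|Y-Y_s|\le e^{-3\Gamma T}$ we have $q_s(Y)\in\mathcal B_s$, so $|P(q_s,Y)|\le1$. Thus the second derivatives of $P(q_s,\cdot)$ are at most $Ce^{6\Gamma T}$ on the ball of half this radius.

For real $Y$ with $|Y-Y_s|\le e^{-6\Gamma T}$, the flow $M^{s,Y}$ stays within $Ce^T|Y-Y_s|$ of $M^s$ up to time $T+1$. So $f^{s,Y}$ exists up to that time, and
\[
|f^{s,Y}(x_*,T)-f^{s,Y_s}(x_*,T)|\le Ce^T|Y-Y_s|.
\]
By Proposition \ref{prop:Phi} and \eqref{eq:qs}, we also have $|P(q_s,Y)-f^{s,Y}(x_*,T)|\le e^{-18\Gamma T}$. Difference quotients with step $e^{-6\Gamma T}$ now give \eqref{eq:dY}.

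\textbf{Step 5: the derivative is a large positive functional.} Fix $s\in\mathcal C$ and let $\xi=DG(q_s(Y_s))$. Let $0\le\psi\le1$ be a cutoff function that equals $1$ on $B_{R_0}$ and is supported in $B_{R_1}$. We claim that $\xi$ is positive, and that
\begin{equation}\label{eq:xi}
\xi(\psi)\ge C^{-1}e^{(1+\delta)(T-t_3)},\qquad\|\xi\|\lesssim\xi(\psi).
\end{equation}

Let $U_j$ be the derivative of $\Phi_j$ along the orbit of $q_s(Y_s)$. By Proposition \ref{prop:Phi}(3) and the maximum principle, $U_j$ is a positive operator, defined on all bounded continuous functions on $\Omega_j$. Since $\chi=1$ on $B_{R_2}$, Proposition \ref{prop:growth}(2) gives
\[
U_{b-1}\cdots U_a\psi\ge C^{-1}e^{(1+\delta)(b-a)}\psi .
\]
Put $\xi_j(h)=(U_{T-1}\cdots U_jh)(x_*)$, so that $\xi=\xi_{t_3}$. We get the first inequality in \eqref{eq:xi}, and also $\xi_j(\psi)\le C\xi(\psi)$ for $t_3\le j\le T$.

By Lemma \ref{lem:gauss} and \eqref{eq:weight}, $U_jw\le w+C\psi$. So $\xi_j(w)\le\xi_{j+1}(w)+C\xi(\psi)$. Summing over $j$ gives
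\[
\|\xi\|\le\xi(w)\le w(x_*)+CT\xi(\psi)\lesssim\xi(\psi).
\]

\textbf{Step 6: changing the flow.} Let $s'\in\mathcal C$ with $s'\ne s$, and put $h=f^{s',Y_s}-f^{s,Y_s}$. The two flows have the same center, so by \eqref{eq:avoid} $h$ does not vanish. By Proposition \ref{prop:growth}(1) and continuity, $h$ has one sign on $B_{R_1}\times[t_2,t_3]$.

Along a trajectory outside $B_{R_0}$ we have $\partial_t|x|\ge|x|/4$. So a trajectory through a point of $B_{2R}$ at time $t_3$, followed backward, enters $B_{R_1}$ within time $4\log(2R)<u$. Hence $h(\cdot,t_3)$ has one sign on the support of $\chi$. Put $\iota=\inf_{B_{R_1}}|h(\cdot,t_3)|$. Since $\xi$ is positive,
\begin{equation}\label{eq:lower}
\big|\xi\big(F_{s'}(Y_s)-F_s(Y_s)\big)\big|\ge\iota\,\xi(\psi).
\end{equation}

Next we show that
\begin{equation}\label{eq:upper}
|q_{s'}-q_s|\lesssim\iota+e^{-T}.
\end{equation}
By Proposition \ref{prop:growth}(2) and (3), $\sup_{B_{R_1}}|h(\cdot,j)|\le C\iota$ for $t_2<j\le t_3-2$. Let $d'_j$ be the distance between $M^{s,Y_s}$ and $M^{s',Y_s}$ defined with the exponent $p'$. For these $j$, \eqref{eq:D2} gives
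\[
d'_j\le\max\{\omega^{1/2},\ e^{-1/\beta}d'_{j-1},\ C\iota\}.
\]
Since $u/\beta=T$, iteration yields $d'_{t_3-20}\le C(\iota+e^{-T})$. By \eqref{eq:D3}, the two flows satisfy $D\lesssim\iota+e^{-T}$ on $B_{12R}\times[t_3-10,t_3+10]$.

Replacing $Y_s$ by any other $Y$ applies the same small spacetime translation to both underlying MCFs. So $|f^{s',Y}-f^{s,Y}|\lesssim\iota+e^{-T}$ on $B_{10R}\times[t_3-1,t_3]$ for every $Y$. The Schauder estimates and \eqref{eq:qs} give \eqref{eq:upper}.

\textbf{Step 7: conclusion.} Put $\Theta=e^{\delta T/2}$. If $|q_{s'}-q_s|\ge1/\Theta$, then $\iota\gtrsim|q_{s'}-q_s|$ by \eqref{eq:upper}. At $(q_s,Y_s)$ we have $\nabla_qP\cdot q=D\Pi(q_s(Y_s))\,q(Y_s)$ for $q\in\mathcal V$. So \eqref{eq:qs}, \eqref{eq:DPi}, \eqref{eq:xi} and \eqref{eq:lower} give
\[
|\nabla_qP\cdot(q_{s'}-q_s)|\gtrsim\xi(\psi)\,|q_{s'}-q_s|,\qquad|\nabla_qP|\lesssim\xi(\psi).
\]
This is hypothesis (2) of Lemma \ref{lem:Sard} for $Z=\{(q_s,Y_s):s\in\mathcal C\}$, with $\kappa^{-1}\lesssim1$.

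Suppose the set of all $q_s$ has diameter larger than $2/\Theta$. Then every $s$ admits such an $s'$, and \eqref{eq:xi} and \eqref{eq:choice} give
\[
|\nabla_qP|\gtrsim\xi(\psi)\gtrsim e^{(1+3\delta/4)T}.
\]
Together with \eqref{eq:dY}, this is hypothesis (1). Apply Lemma \ref{lem:Sard} with a fixed integer $N'\ge m/\eps$. It divides $\mathcal C$ into $e^{\eps T+o(T)}$ sets, in each of which $|q_s-q_{s'}|\lesssim e^{-\delta T/2}$. If the diameter is at most $2/\Theta$, one set suffices.

For $s,s'$ in one of these sets, \eqref{eq:qs} shows that $M^{s,Y_s}_{t_3}$ and $M^{s',Y_s}_{t_3}$ come within $e^{-\delta T/3}$ of each other. They are dilates, by the factor $e^{t_3/2}>1$, of translates of $\bM^s_\tau$ and $\bM^{s'}_\tau$ by the same vector, at the same time $\tau$. By \eqref{eq:avoid}, $c|s-s'|\le e^{-\delta T/3}$. Summing over the $Ce^{\eps T}$ classes gives \eqref{eq:goal}.
\end{proof}

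\subsection{Generic perturbations}\label{SS:generic}

\begin{proof}[Proof of Theorem \ref{thm:residual}]
For an integer $k\ge1$, let $\mathcal G_k$ be the set of hypersurfaces from which some flow has a point $X=(x_0,\tau_0)$ with the following properties.
\begin{itemize}
\item $|X|\le k$ and $\tau_0\ge1/k$.
\item The RMCF centered at $X$ is $k$-regular on $\{|x|<t,\ t>k\}$.
\item For every $t>k$ there is a nonzero $\zeta\in H^1(M_t)$, vanishing outside $\overline{B_{k/2}}$, with
\[
\int_{M_t}\big((|A|^2+\tfrac12)\zeta^2-|\nabla\zeta|^2\big)e^{-|x|^2/4}\ge\Big(1+\frac1k\Big)\int_{M_t}\zeta^2e^{-|x|^2/4}.
\]
\end{itemize}
If some flow from $\bM_0$ has a non-cylindrical Type I point, then $\bM_0\in\mathcal G_k$ for some $k$. This follows from Lemma \ref{lem:reach}, the compactness of $\mathcal T$, and the bound $\lambda_1>1+\delta$ in the proof of Proposition \ref{prop:growth}.

Suppose that elements of $\mathcal G_k$ converge smoothly to $\bM_0$. By the compactness theorem for integral Brakke flows \cite{I}, the flows and the points subconverge. The rescaled flows converge smoothly in $\{|x|<t,\ t>k\}$. After normalization the functions $\zeta$ are bounded in $H^1$, so the inequality passes to the limit.

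The limit point is therefore tame, and its tangent flows have $\lambda_1\ge1+1/k$. Cylinders have $\lambda_1\le1$, so the point is not cylindrical. Apply Theorem \ref{thm:main} to families of parallel hypersurfaces. It shows that the closure of $\mathcal G_k$ has empty interior. The complement of $\bigcup_k\overline{\mathcal G_k}$ is the required residual set.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (1), every point at time $\tau_0$ is of Type I. For (2), it suffices to show that a point with such a tangent flow $\Sigma$ is of Type I. This is known; compare \cite[Section 9]{CS} and \cite[Section 6]{SX}. We recall the argument.

A closed or asymptotically conical tangent flow of multiplicity one is unique \cite{Sc,CS}. So $M_t\to\Sigma$, locally smoothly by unit regularity. On balls of any fixed radius far from the origin, $\Sigma$ is empty or is a graph with small gradient. For a fixed large $R_*$, the same therefore holds for $M_t$ near all points $y$ with $|y|=R_*$, once $t\ge t_*$.

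Pseudolocality \cite[Theorem 1.5]{INS}, the interior estimates \cite{EH} and the avoidance principle now apply. They show that $M_{t+\sigma}$ is smooth with bounded curvature, or empty, near $e^{\sigma/2}y$ for all $\sigma\ge1$. Together with the smooth convergence on $B_{2R_*}$, this bounds the curvature on $\{|x|\le R_*e^{(t-t_*)/2}\}$ for large $t$. This region is a backward parabolic neighborhood of the point.
\end{proof}

\section{Graphical estimates}\label{S:graph}

In this section we prove Lemma \ref{lem:reach} and Proposition \ref{prop:dist}. Both follow from the maximum principle for equation \eqref{eq:graph}.

\begin{proof}[Proof of Lemma \ref{lem:reach}]
Fix a small $\eps=\eps(n,C_*)$, and let
\[
\vartheta(x,t)=\inf\{|f|:f\ne0,\ x+f\bn(x)\in M_t\}.
\]
This function is bounded below by a positive constant on compact sets. Where $\vartheta\le\eps$, a second sheet passes near $x$. The two sheets are disjoint and have bounded curvature, so they are nearly parallel, and the second is locally a graph over the first.

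Put $\varsigma=|x|^2/(4\rho^2)$ and $b=\kappa(t)(1-\varsigma)$. Here $\kappa$ is smooth and nondecreasing, $\kappa'\le\kappa/8$, and $\kappa=\eps$ for large $t$. We start at a large time, after which $\rho'/\rho\le1/4$, with $\kappa$ so small that $b<\vartheta$. On $\{\varsigma\le1\}$,
\[
(\partial_t-\Delta)b\le\frac b8+\kappa\Big(\frac n{2\rho^2}-\frac\varsigma2\Big).
\]
Suppose that $b$ touches $\vartheta$ for a first time. At that point the graph function $f>0$ of a second sheet satisfies
\[
f=b,\qquad\nabla f=\nabla b,\qquad\nabla^2f\ge\nabla^2b,\qquad\partial_tf\le\partial_tb .
\]
Since $|\nabla b|+|\nabla^2b|\le C\kappa$, equation \eqref{eq:graph} gives $(\partial_t-\Delta)b\ge b/2-C\kappa^2$. Hence
\[
\tfrac38(1-\varsigma)+\tfrac12\varsigma\le C\eps+\frac n{2\rho^2},
\]
which is false for small $\eps$ and large $\rho$. So $\vartheta\ge\eps/2$ on $\{|x|<\rho+1\}$ for large $t$. Together with the curvature bound, this gives a tubular neighborhood of definite width.
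\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dist}]
It suffices to treat $\sigma\le\theta$, for a small $\theta=\theta(n,\Lambda)$, with $R/3$ replaced by $\rho=cR$ for a small $c$. The general case follows from a bounded number of iterations. The Gaussian factors combine because $|y_1+\dots+y_k|^2\le k\sum|y_i|^2$.

By symmetry assume $x\in M_{t+\sigma}$, and let $y_0\in M_t$ be the initial point of its trajectory. Since $y_0=e^{-\sigma/2}x+O(1)$, we may center the estimate at $y_0$. With $\gamma$ as in Lemma \ref{lem:gauss}, put
\[
\mathfrak m=\sup_{|y-y_0|\le\rho}e^{-\gamma|y-y_0|^2/2}D(y,t)+e^{-\gamma\rho^2/2}.
\]
We must show that $D(x,t+\sigma)\le C\mathfrak m$. Fix a small $\eps=\eps(n,\Lambda)$. If $\mathfrak m\ge\eps e^{-50\gamma}$, this follows from $D\le1$.

Otherwise define $\rho'\in[10,\rho]$ by $\mathfrak m\,e^{\gamma\rho'^2/2}=\eps$. Then $D(\cdot,t)\le\eps$ on $B_{\rho'}(y_0)$. Up to a common dilation, both flows move with bounded speed. So if $\theta$ is small, $M'$ remains the graph of a function $|f|\le3\eps$ over the trajectories starting in $B_{\rho'-1}(y_0)$. This function solves an $\eps_0$-perturbed equation, and $|f(\cdot,t)|\le2D(\cdot,t)$. Lemma \ref{lem:gauss} gives
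\[
|f(y_0,t+\sigma)|\le C\big(\mathfrak m+\eps e^{-\gamma(\rho'-1)^2}\big)\le C\mathfrak m.\qedhere
\]
\end{proof}

\section{The separation of slowly moving orbits}\label{S:slow}

In this section we prove Proposition \ref{prop:slow}. The argument is a variant of Simon's three annulus argument \cite{Si}. We use the fact that $L_\Sigma$ has discrete spectrum on a properly embedded shrinker with bounded curvature and finite entropy. This holds because the Gaussian $H^1$ space embeds compactly in the Gaussian $L^2$ space; see \cite[Appendix B]{BW}.

\begin{proof}[Proof of Proposition \ref{prop:slow}]
Suppose there is a sequence of counterexamples with $\kappa\to0$ and $C\to\infty$, so that $R\to\infty$. We omit its index and pass to subsequences freely.

For $\zeta\in C_c^\infty(\R^{n+1})$,
\[
\Big|\frac d{dt}\int_{M_t}\zeta e^{-|x|^2/4}\Big|\le C_\zeta\big(\|\phi\|+\|\phi\|^2\big).
\]
By \eqref{eq:slow} and the Cauchy--Schwarz inequality, the integral of the right side over $[a,a+\ell']$ tends to zero. So the slices $M_t$ converge locally smoothly to a single $\Lambda$-regular shrinker $\Sigma$, uniformly for $t\in[a,a+\ell']$. The same holds for $M'_t$, with the same limit because $d_a\to0$. In particular $d_j\to0$ uniformly in $j$.

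Choose $\mu'\in(\mu/2,\mu)$ outside the spectrum of $L_\Sigma$. Let the integer $j\in[a,a+\ell']$ maximize $e^{-\mu'j}d_j$. If $j-a$ stays bounded, then $d_j\le Cd_a$ by \eqref{eq:D1}. If $a+\ell'-j$ stays bounded, we use $d_j\le1$. In either case the asserted inequality holds with a bounded constant, a contradiction.

So both $j-a$ and $a+\ell'-j$ tend to infinity. For each fixed integer $i$ we then eventually have $d_{j+i}\le e^{\mu'i}d_j$. Taking $i=-1$, we see that $d_j>\omega^{1/2}$. By \eqref{eq:D2}, $D(\cdot,j)/w\le e^{-2}d_j$ outside $B_{R_0}$. Hence the supremum that defines $d_j$ is attained in $\overline{B_{R_0}}$.

Let $f$ be the graph function of $M'$ over $M$, which exists on larger and larger sets. By \eqref{eq:D1} and the Schauder estimates, $f(\cdot,j+t)/d_j$ converges locally smoothly to a solution $h$ of $\partial_th=L_\Sigma h$ on $\Sigma\times\R$. It satisfies $h(\cdot,0)\not\equiv0$ and $|h|\le Ce^{\mu't}w$, and its derivatives also grow at most polynomially in $x$.

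Let $\varphi$ be an eigenfunction of $L_\Sigma$ with eigenvalue $\lambda$. The Gaussian inner product $\langle h(\cdot,t),\varphi\rangle$ is a constant multiple of $e^{\lambda t}$, and it is $O(e^{\mu't})$ on all of $\R$. Since $\lambda\ne\mu'$, it vanishes. The eigenfunctions are complete, so $h\equiv0$. This is a contradiction.
\end{proof}

\appendix
\section{Proof of Proposition \ref{prop:Phi}}\label{App}

Label the trajectories by their positions at time $j$. Let $\chi_j$ be the function that is constant along trajectories and equals $\chi$ at time $j$. For $g\in E_j$, consider the problem
\begin{equation}\label{eq:trunc}
\partial_tv=\cJ v+\chi_jQ(v)\ \text{ in }\Omega_j\times(j,j+1],\qquad v|_{\partial\Omega_j}=0,\qquad v(\cdot,j)=g .
\end{equation}
Let $\mathcal X$ be the complex parabolic H\"older space $C^{2,\alpha}$ on $(M_j\cap B_{3R/2})\times[j,j+1]$.

First consider the linear problem, with $\chi_jQ(v)$ replaced by a function $F\in C^\alpha$ supported in the support of $\chi_j$. The maximum principle and the interior Schauder estimates, taken up to the initial time, give
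\[
\|v\|_{\mathcal X}\le C(\|g\|+\|F\|_{C^\alpha}).
\]
The constant does not depend on $R$ or on the boundary of $\Omega_j$.

Since $Q$ is rational and vanishes to second order, $v\mapsto\chi_jQ(v)$ is holomorphic from a small ball of $\mathcal X$ to $C^\alpha$, with derivative $O(\|v\|_{\mathcal X})$. The contraction mapping theorem therefore solves \eqref{eq:trunc} for $g$ in a ball of uniform radius. The solution is holomorphic in $g$, is real for real $g$, and satisfies $\|v\|_{\mathcal X}\le C\|g\|$.

Define $\Phi_j(g)=\chi v(\cdot,j+1)$. Since $\frac65e^{-1/2}<\frac45$, this only involves trajectories that start in $B_{4R/5}$. Property (1) follows from the Cauchy estimates on a smaller ball. Property (3) follows by differentiating \eqref{eq:trunc} in $g$.

For (2), take $g=\chi f(j)$. On the trajectories starting in $B_R$, both $v$ and $f$ are small solutions of \eqref{eq:graph} with the same initial values. Their difference solves an $\eps_0$-perturbed equation. By Lemma \ref{lem:gauss}, it is at most $Ce^{-\gamma R^2/100}$ on the trajectories starting in $B_{9R/10}$. The Schauder estimates give the same bound in $C^{2,\alpha}$ on those starting in $B_{4R/5}$. This proves (2) when $\gamma_0<\gamma/100$ and $R$ is large. \qed

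\end{document}
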